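\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbX}{\mathbb X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title[Ideal MHD without regularity across the field lines]
{Well-posedness of two-dimensional ideal incompressible MHD
without regularity across the field lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the ideal incompressible MHD equations in a planar channel for data
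that are regular along the magnetic field lines and merely bounded and
measurable across them. Such data may carry any number of current-vortex sheets
and may be discontinuous everywhere. We prove local well-posedness under a local
sub-Alfv\'enic condition, beyond whose threshold the linearized problem has
unbounded growth rates. In the periodic channel, the solution is the only
bounded weak solution that satisfies the local energy inequalities for the two
Els\"asser fields. In the infinite channel, small localized perturbations of a
uniform field give global solutions, which split into two Alfv\'en waves.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Presentation of the problem}
Let $\bbX$ be $\bbT=\bbR/2\pi\mathbb Z$ or $\bbR$, and let $(x,y)$ be the
coordinates in the channel $\Omega=\bbX\times(0,1)$. We study the system
\begin{equation}\label{mhd}
\left\{\begin{aligned}
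&\pa_tu+u\cdot\na u-h\cdot\na h+\na p=0&&\text{in }\Omega,\\
&\pa_th+u\cdot\na h-h\cdot\na u=0,\qquad \dv u=\dv h=0&&\text{in }\Omega,\\
&u_2=h_2=0&&\text{on }\pa\Omega,
\end{aligned}\right.
\end{equation}
for the velocity $u$, the magnetic field $h$ and the total pressure $p$. The
Els\"asser fields $Z^\pm=u\pm h$ satisfy
$\pa_tZ^\pm+Z^\mp\cdot\na Z^\pm+\na p=0$. We write $z^\pm=u_1\pm h_1$ for their
first components.

A vector field is called \emph{solenoidal} if it is divergence free and tangent
to the walls in the weak sense. A \emph{weak solution} consists of bounded
solenoidal fields $Z^\pm$ and a pressure
$p\in L^1_{loc}([0,T)\times\overline\Omega)$ such that
\begin{equation}\label{weak}
\iint Z^\pm\cdot(\pa_t+Z^\mp\cdot\na)\xi+p\dv\xi
\;+\int Z_0^\pm\cdot\xi(0)=0
\end{equation}
for all Lipschitz fields $\xi$ that have compact support in
$[0,T)\times\overline\Omega$ and are tangent to the walls. It is
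\emph{dissipative} if, for both signs,
\begin{equation}\label{diss}
\iint\tfrac12|Z^\pm|^2(\pa_t+Z^\mp\cdot\na)\varphi+p\,Z^\pm\cdot\na\varphi
\;+\int\tfrac12|Z^\pm_0|^2\varphi(0)\ge0
\end{equation}
for all Lipschitz $\varphi\ge0$ with such support. These are the analogues of
the local energy inequality of \cite{DR}. They say that the local dissipation of
energy dominates the local defect of cross helicity.

A current-vortex sheet is a weak solution that jumps across one field line and
is smooth elsewhere. It is usually found by solving a free boundary problem. Our
goal is a theory of the Cauchy problem in which the discontinuities are
arbitrary and need not be tracked.

We assume that $h_1$ is bounded below by a positive constant. After a scaling,
the flux $\int_0^1h_1\,dy$ equals $1$. The flux function
$\psi=\int_0^yh_1\,dy'$ satisfies $h=(\pa_y\psi,-\pa_x\psi)$, and the field
lines $\{\psi=a\}$, $0\le a\le1$, are graphs $y=Y(t,x,a)$. We regard
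\begin{equation}\label{defV}
V=(v,g),\qquad v=\Big(\frac{u_1}{h_1},\,u_2-\frac{u_1h_2}{h_1}\Big),\qquad
g=\Big(-\frac1{h_1},\,\frac{h_2}{h_1}\Big)
\end{equation}
as a function of $(t,x,a)$. The state $u=0$, $h=e_1$ corresponds to
$V_*=(0,g_*)$, where $g_*=(-1,0)$. At fixed $a$, the derivative $\pa_x$ is the
derivative $h_1^{-1}h\cdot\na$ along the field. Hence the norm
\[
\|f\|_{X^k}=\|f\|_{L^2_aH^k_x}+\|f\|_{L^\infty_aH^{k-2}_x}
\]
contains no derivative across the field. A weak solution is called
\emph{laminated} if $\inf h_1>0$, the flux is $1$,
$V-V_*\in L^\infty_tX^5$ and $\na p\in L^\infty_t(L^2\cap L^\infty)$.

\subsection{Background and related works}
Without a magnetic field, vortex sheets suffer from the Kelvin--Helmholtz
instability. Even the flat sheet has infinitely many weak evolutions with
non-increasing energy \cite{Sze}, and the classical weak--strong uniqueness
principle \cite{BDS} does not reach discontinuous flows. The approximation of
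sheets by thin layers has been justified for analytic data; see \cite{EFM} and
its references.

Syrovatskij \cite{Syr} and Axford \cite{Axf} discovered that a tangential field
can remove the instability. For a sheet in the plane, with fields $h^{(1)}$ and
$h^{(2)}$ on its two sides, their condition reads
\begin{equation}\label{syr}
|[u]|^2<2\big(|h^{(1)}|^2+|h^{(2)}|^2\big).
\end{equation}
In three dimensions, estimates under a stronger condition were obtained by
Trakhinin \cite{Tra} and by Coulombel--Morando--Secchi--Trebeschi \cite{CMST}.
Sun--Wang--Zhang \cite{SWZ} proved local well-posedness under the strict
Syrovatskij condition. Li--Li \cite{LL} treated surface tension and its
vanishing limit, and Liu--Xin \cite{LX} treated interfaces that are not graphs.
Near a uniform field, global smooth solutions go back to Bardos--Sulem--Sulem
\cite{BSS}; see also \cite{CL1,HXY}. Cai--Lei \cite{CL2} constructed global
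planar solutions with one sheet, and Cai \cite{Cai} did so for the
plasma--vacuum problem.

All these theories require the fields to be at least Lipschitz away from a
single interface. The velocity is also Lipschitz in Hmidi's work \cite{Hmi} on
MHD vortex patches, which uses Chemin's regularity along vector fields
\cite{Che}. At the other extreme, bounded weak solutions are very flexible in
three dimensions, while in the plane they retain the transport of the flux
function \cite{FLS}. To our knowledge, neither well-posedness without
transversal regularity nor weak--strong uniqueness of a current-vortex sheet was
known.

Our approach rests on one observation. In the variables \eqref{defV}, the system
\eqref{mhd} is a family of one-dimensional wave equations indexed by $a$. They
are coupled only by a \emph{linear} incompressibility constraint with
\emph{constant} coefficients, and the nonlinear terms differentiate $V$ only in
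$x$. The constraint lets the pressure trade one derivative in $x$ for
boundedness in $a$. The same structure gives a relative energy in which two
solutions are compared on equal flux labels, and not at equal points.

Several ingredients have precedents. The view of field lines as strings goes
back to Newcomb \cite{New}. The flux function was used to recover derivatives in
MHD boundary layers in \cite{LXY}, and as a coordinate in \cite{HLY}. Combining
energy and cross helicity is the idea behind the energy--Casimir method
\cite{HMRW} and the symmetrizers of \cite{Tra,CMST}. Sub-Alfv\'enic criteria for
the linear stability of parallel flows are classical \cite{HT}. Weights carried
by the two families of characteristics appear in \cite{BSS,HXY,LYY,Zha}.

\subsection{Main results}
Our stability condition asks for a continuous function $U$ such that
\begin{equation}\label{stab}
h_1-|u_1-U|\ge c_0>0\qquad\text{almost everywhere.}
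\end{equation}
In other words, $U$ separates the backward Alfv\'en speeds $z^-$ from the
forward speeds $z^+$. In the periodic channel, continuous data with $h_1>0$
always satisfy it, with $U=u_1$. At a sheet it means
$|[u]|<|h^{(1)}|+|h^{(2)}|$.

\begin{theorem}\label{thm1}
Let $k\ge5$ be an integer, and let $u_0,h_0$ be bounded solenoidal fields, with
$h_0$ of unit flux. Assume that $V_0-V_*\in X^k$, and that \eqref{stab} holds
with the constant $2c_0$ for some $U\in W^{1,\infty}(\Omega)$. Then there is
$T>0$, depending only on $c_0$, $\|U\|_{W^{1,\infty}}$, $\|h_0\|_{L^\infty}$ and
$\|V_0-V_*\|_{X^5}$, such that \eqref{mhd} has a unique laminated solution on
$[0,T]$. It has the following properties.
\begin{itemize}
\item[1.] $V-V_*\in L^\infty(0,T;X^k)$, condition \eqref{stab} holds, and
\eqref{diss} holds with equality.
\item[2.] For any other laminated solution $V'$ on $[0,T]$,
\[
\|V(t)-V'(t)\|_{L^2_aH^1_x}\le C\|V_0-V'_0\|_{L^2_aH^1_x}.
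\]
\item[3.] For almost all $a,a'$,
\[
\|V(t,\cdot,a)-V(t,\cdot,a')\|_{H^1}
\le C\big(\|V_0(\cdot,a)-V_0(\cdot,a')\|_{H^1}+|a-a'|\big).
\]
\end{itemize}
The constant $C$ depends only on the quantities that determine $T$ and, in
part 2, on the bounds for $\|V'-V_*\|_{X^5}$ and $h_1'$.
\end{theorem}

For example, let $\Phi$ and $\Psi$ be Lipschitz in $a$ with values in $H^k_x$,
vanish at $a=0,1$, and satisfy $|\pa_a\Phi|,|\pa_a\Psi|\le\frac12$. Then
$v=(\pa_a\Psi,-\pa_x\Psi)$ and $g=g_*+(\pa_a\Phi,-\pa_x\Phi)$ are admissible
with $U=0$. The functions $\pa_a\Phi$ and $\pa_a\Psi$ may be discontinuous at
every $a$. Part 3 shows that no new discontinuity is created. In particular,
piecewise regular data give current-vortex sheets in the usual sense, on a time
interval independent of their number and of the distances between them.

Uniqueness persists in a class that has no regularity at all.

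\begin{theorem}\label{thm2}
Let $\bbX=\bbT$. Suppose that a laminated solution on $[0,T]$ satisfies
\eqref{stab} for some $U\in C([0,T]\times\overline\Omega)$. Then every
dissipative weak solution with the same initial data has the same $u$ and $h$.
\end{theorem}

The competing solution is only assumed to be bounded, and its field lines need
not be graphs. Thus a sheet satisfying \eqref{stab}, flat or curved, cannot open
into a turbulent mixing zone within this class.

Near a uniform field the solutions are global.

\begin{theorem}\label{thm3}
Let $\bbX=\bbR$. There is $\ep_0>0$ with the following property. Let $u_0,h_0$
be bounded solenoidal fields, with $h_0$ of unit flux and
$\inf h_{0,1}>0$, such that
\[
\langle x\rangle^4\sum_{j\le9}|\pa_x^j(V_0-V_*)|\le\ep\le\ep_0
\qquad\text{almost everywhere.}
\]
Then the laminated solution exists for all $t\ge0$, and
\[
|Z^\pm\mp e_1|\le C\ep\langle x\pm t\rangle^{-4},\qquad
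|\na p|\le C\ep^2\langle x+t\rangle^{-4}\langle x-t\rangle^{-4}.
\]
Moreover, there are bounded profiles $V_L,V_R$ such that
\[
|V(t,x,a)-V_*-V_L(x+t,a)-V_R(x-t,a)|\le C\ep^2\langle t\rangle^{-3}.
\]
\end{theorem}

\begin{remark}
For one sheet, \eqref{stab} agrees with \eqref{syr} when
$|h^{(1)}|=|h^{(2)}|$, and it is stronger otherwise. The difference comes from
asking for estimates that do not depend on the thickness of the layers:
Proposition \ref{prop-sharp} shows that such estimates fail for the linearized
problem as soon as $|[u]|>|h^{(1)}|+|h^{(2)}|$. The number of derivatives along
the field has not been optimized. Our results are two-dimensional; see Section
\ref{sec-3d}.
\end{remark}

Section 2 collects facts on the flux coordinate and the pressure, and Section 3
derives the system for $V$. The energy estimates are in Section 4. Theorems
\ref{thm1}, \ref{thm2} and \ref{thm3} are proved in Sections 5, 6 and 7.
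Section 8 discusses the threshold and some other settings.

\section{Flux coordinate and the pressure}
\begin{lemma}\label{lem-psi}
For any weak solution, $\psi=\int_0^yh_1\,dy'$ is Lipschitz in $(t,x,y)$, takes
time-independent values on the walls, and satisfies
$(\pa_t+Z^\pm\cdot\na)\psi=0$.
\end{lemma}
\begin{proof}
Since $h$ is solenoidal, $h=(\pa_y\psi,-\pa_x\psi)$. Subtracting the two
identities \eqref{weak} with $\xi=(\xi_1,0)$ gives
\[
\iint h_1\pa_t\xi_1+(u\cdot\na\psi)\pa_y\xi_1+\int h_{0,1}\xi_1(0)=0.
\]
Taking $\xi_1$ independent of $y$ shows that the flux is conserved. Taking
$\xi_1=\int_y^1\varphi\,dy'$ gives $\pa_t\psi+u\cdot\na\psi=0$. Finally,
$h\cdot\na\psi=0$.
\end{proof}

From now on, except in Section 6, $\pa_t$ and $\pa_x$ are taken at fixed $a$,
and subscripts $t,x,a$ denote derivatives. We keep $\na$ for the physical
gradient and set $\na'=(\pa_x,\pa_a)$. We abbreviate $L^qH^j=L^q_aH^j_x$ and
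$\|V\|_k=\|V-V_*\|_{X^k}$. Put
\[
J=-g_1=\frac1{h_1},\qquad
\cA=\begin{pmatrix}J&-g_2\\-g_2&(1+g_2^2)/J\end{pmatrix},\qquad \cG=\cA^{-1}.
\]
The matrix $\cA$ is symmetric and positive, with determinant $1$. Note that
$z^\pm=(v_1\pm1)/J$. Let $\cK_R$ be the set of pairs $V$ of solenoidal fields in
the variables $(x,a)$ such that $\|V\|_5\le R$ and $J\ge1/R$. On $\cK_R$, the
functions $V,V_x,V_{xx}$ are bounded and $\cA$ is uniformly elliptic.

A solenoidal field $f\in L^2$ is orthogonal to every gradient $\na'q\in L^2$.
For $\bbX=\bbR$ this follows by a cut-off, using $\int_0^1f_1\,da=0$ and the
Poincar\'e inequality in $a$. Integrating $\pa_af_2=-\pa_xf_1$ and
$\pa_aq_x=\pa_xq_a$ in $a$, we also get
\begin{equation}\label{trace}
\|f_2\|_{L^\infty H^{j-1}}\le\|f\|_{L^2H^j},\qquad
\|q_x\|_{L^\infty H^{j-1}}\le C\|\na'q\|_{L^2H^j}.
\end{equation}
The same inequalities hold on any interval in $x$.

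\begin{lemma}\label{lem-p}
Let $V\in\cK_R$ and $F\in L^2$. There is a unique gradient $\na'p\in L^2$ such
that $F+\cA\na'p$ is solenoidal, and $\|\na'p\|_{L^2}\le C\|F\|_{L^2}$. For
$k\ge5$, with $C=C(R,k)$,
\begin{align*}
\|\na'p\|_{X^{k-1}}&\le C\big(\|F\|_{X^{k-1}}+\|V\|_k\|F\|_{X^4}\big),\\
\|\na'p\|_{L^\infty H^{k-2}}&\le
C\big(\|F\|_{X^{k-1}}+\|V\|_k\|F\|_{X^4}+\|F_2\|_{L^\infty H^{k-2}}\big).
\end{align*}
\end{lemma}
\begin{proof}
The first assertion is the Lax--Milgram lemma on the space of gradients. Set
$f=F+\cA\na'p$. The derivatives $\pa_x^jf$ are solenoidal, so difference
quotients in $x$ give
\begin{equation}\label{p-ind}
\|\pa_x^j\na'p\|_{L^2}+\|\pa_x^jf\|_{L^2}
\le C\big\|\pa_x^jF+[\pa_x^j,\cA]\na'p\big\|_{L^2}.
\end{equation}
As $\cA_x$ and $\cA_{xx}$ are bounded, the $L^2H^2$ norms of $\na'p$ and $f$ are
at most $C\|F\|_{X^4}$. By \eqref{trace}, so are the $L^\infty H^1$ norms of
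$p_x$ and $f_2$. The remaining derivative is given algebraically by
\begin{equation}\label{pa}
p_a=\cA_{22}^{-1}\big(f_2-F_2-\cA_{21}p_x\big).
\end{equation}
Hence $\|\na'p\|_{L^\infty}\le C\|F\|_{X^4}$. Now \eqref{moser1} yields
\[
\|[\pa_x^j,\cA]\na'p\|_{L^2}\le
C\big(\|\na'p\|_{L^2H^{j-1}}+\|V\|_k\|F\|_{X^4}\big),\qquad j\le k-1.
\]
Induction in \eqref{p-ind} bounds $\na'p$ and $f$ in $L^2H^{k-1}$. Then
\eqref{trace} bounds $p_x$ and $f_2$ in $L^\infty H^{k-2}$. Both estimates
follow from \eqref{pa} and \eqref{moser2}.
\end{proof}

\section{Reformulation of the problem}
Set $D_\pm=\pa_t+z^\pm\pa_x$ and $F(V)=2u_1v_x+z^+z^-g_x$. The new system is
\begin{equation}\label{S}
\left\{\begin{aligned}
&v_t+2u_1v_x+z^+z^-g_x+\cA\na'p=0,\\
&g_t=v_x,\\
&v\text{ and }g\text{ are solenoidal in }(x,a).
\end{aligned}\right.
\end{equation}
Its pressure is given by Lemma \ref{lem-p} with $F=F(V)$. By \eqref{trace},
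$v_2$ and $g_2$ belong to $L^\infty H^{k-1}$. Therefore
$\|F(V)\|_{X^{k-1}}+\|F_2(V)\|_{L^\infty H^{k-2}}\le C\|V\|_k$ on $\cK_R$, and
\begin{equation}\label{pest}
\|\na'p\|_{L^2H^{k-1}}+\|\na'p\|_{L^\infty H^{k-2}}\le C(R,k)\|V\|_k.
\end{equation}
The second term has as many derivatives as the $L^\infty_a$ part of $\|V\|_k$.
This is what closes the estimates.

We write \eqref{S} as $V_t=\cF(V)$, where $\cF(V)=(-F(V)-\cA\na'p,\,v_x)$ is a
pair of solenoidal fields. On $\cK_R$,
\begin{equation}\label{tame}
\|\cF(V)\|_{X^{k-1}}\le C(R,k)\|V\|_k.
\end{equation}
If $V'\in\cK_R$ is another state and $\delta$ denotes differences, then
\begin{equation}\label{dp}
\delta F+(\delta\cA)\na'p'+\cA\na'\delta p\quad\text{is solenoidal.}
\end{equation}
So, by Lemma \ref{lem-p}, $\cF$ is locally Lipschitz from $X^k$ to $X^{k-1}$,
and $\|\na'\delta p\|_{L^2}\le C\|\delta V\|_{L^2H^1}$.

\begin{proposition}\label{prop-equiv}
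Through \eqref{defV}, laminated solutions correspond exactly to solutions of
\eqref{S} that stay in some $\cK_R$ and have $\int_0^1J\,da=1$ initially. They
satisfy
\begin{equation}\label{line}
D_\mp Z^\pm=-\na p,\qquad \na p=\big(p_x-g_2p_a/J,\ p_a/J\big),
\end{equation}
and \eqref{diss} holds with equality.
\end{proposition}
\begin{proof}
For a laminated solution, Lemma \ref{lem-psi} shows that $Y$ is Lipschitz and
\begin{equation}\label{Y}
Y_a=J,\qquad Y_x=g_2,\qquad Y_t=v_2.
\end{equation}
Thus $g$ is solenoidal. So is $v$, because $dx\,dy=J\,dx\,da$ and
$v\cdot\na'\varphi=Ju\cdot\na\varphi$. Then \eqref{Y} gives $g_t=v_x$.
Conversely, let $V$ solve \eqref{S} and put $Y=\int_0^aJ\,da'$. The constraints
and $g_t=v_x$ give \eqref{Y} and $Y(t,x,1)=1$. Inverting \eqref{defV} then
produces solenoidal fields $u,h$ whose flux function is transported.

In both cases $Z^\pm=(z^\pm,Y_t+z^\pm Y_x)$ and $J_t+(Jz^\pm)_x=0$. The physical
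operator $\pa_t+Z^\pm\cdot\na$ becomes $D_\pm$ on Lipschitz test functions. Let
$f$, $f_x$ and $\phi$ be bounded. Changing variables in the weak formulation, we
see that the conservation law with density $f$, flux $fZ^\pm$ and source $\phi$
holds in $\Omega$ if and only if $D_\pm f=\phi$. So \eqref{weak} is equivalent
to \eqref{line}. Taking $f=\frac12|Z^\pm|^2$ gives equality in \eqref{diss}.

It remains to compare \eqref{line} with \eqref{S}. Let $E=v_t+F(V)$. Using
$g_t=v_x$, we compute
\[
JD_\mp z^\pm=D_\mp v_1+z^\pm D_\mp g_1=E_1,\qquad
D_\mp Z_2^\pm=E_2+g_2D_\mp z^\pm.
\]
Hence \eqref{line} is the same as $E=-\cA\na'p$.
\end{proof}

\section{Energy estimates for the linearized system}
\subsection{The basic identity}
Fix a state $V$ for which $V,V_t,V_x$ and $1/J$ are bounded. Let
$\dot V=(\dot v,\dot g)$ be a pair of solenoidal fields such that
\begin{equation}\label{lin}
\dot v_t+2u_1\dot v_x+z^+z^-\dot g_x+\cA\na'q=r_1,\qquad
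\dot g_t-\dot v_x=r_2.
\end{equation}
The unknowns $w^\pm=\dot v+z^\pm\dot g$ satisfy
$|w^+|+|w^-|\sim|\dot V|$ and
\begin{equation}\label{w}
D_\mp w^\pm=-\cA\na'q+r^\pm,\qquad
r^\pm=r_1+z^\pm r_2+(D_\mp z^\pm)\dot g.
\end{equation}
For a bounded Lipschitz function $U(x,a)$, define
\begin{equation}\label{lambda}
\lambda^+=\tfrac J2(U-z^-),\qquad\lambda^-=\tfrac J2(z^+-U).
\end{equation}
Then $\lambda^++\lambda^-=1$, and $\lambda^\pm\ge Jc_0/2$ under \eqref{stab}.
These weights are rough in $a$, but the combination
$\lambda^+w^++\lambda^-w^-=\dot v+U\dot g$ has no rough coefficient.

Let $\chi(t,x)$ be a smooth bounded weight with bounded derivatives. Multiply
\eqref{w} by $\chi\lambda^\pm\cG w^\pm$ and integrate by parts in $x$. If
$\dot V,\dot V_t,\dot V_x,\na'q\in L^2$, we obtain
\begin{equation}\label{id}
\frac d{dt}\sum_\pm\frac12\int\chi\lambda^\pm\cG w^\pm\cdot w^\pm
=\sum_\pm\int\Big(\frac12N^\pm w^\pm\cdot w^\pm
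+\chi\lambda^\pm\cG w^\pm\cdot r^\pm\Big)+\mathcal P,
\end{equation}
where
$N^\pm=\pa_t(\chi\lambda^\pm\cG)+\pa_x(z^\mp\chi\lambda^\pm\cG)$ and
\begin{equation}\label{P}
\mathcal P=-\int\chi\na'q\cdot(\dot v+U\dot g)
=\int q\,\big(\chi_x(\dot v_1+U\dot g_1)+\chi\na'U\cdot\dot g\big).
\end{equation}
The last form is used when $q\in L^2$.

\subsection{Estimates for a regularized system}
For $0\le\nu\le1$ consider
\begin{equation}\label{Snu}
V_t=\cF(V)+\nu V_{xx}.
\end{equation}
On $\cK_R$, the derivative $V_t$ is bounded by $C(R)$, by \eqref{tame}.

\begin{proposition}\label{prop-ap}
Let $V\in\cK_R$ solve \eqref{Snu} on $[0,T]$, with $V-V_*\in C([0,T];X^l)$ for
every $l$. Assume \eqref{stab} with a bounded Lipschitz function $U(x,a)$. Then,
for $k\ge5$,
\[
\|V(t)\|_k^2\le C_0\|V(0)\|_k^2+C\int_0^t\|V(s)\|_k^2\,ds.
\]
Here $C_0$ depends only on $k$, $c_0$ and the $L^\infty$ bounds for $V$, $1/J$
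and $U$. The constant $C$ depends also on $R$ and $\|\na'U\|_{L^\infty}$, but
not on $\nu$.
\end{proposition}
\begin{proof}
For $j\le k$, the pair $\dot V=\pa_x^j(V-V_*)$ solves \eqref{lin} with
$q=\pa_x^jp$, $r_1=\mathcal C_j+\nu\dot v_{xx}$ and $r_2=\nu\dot g_{xx}$, where
\begin{equation}\label{Cj}
\mathcal C_j=-[\pa_x^j,2u_1]v_x-[\pa_x^j,z^+z^-]g_x-[\pa_x^j,\cA]\na'p.
\end{equation}
By \eqref{moser1} and \eqref{pest}, $\mathcal C_j$ is bounded by $C\|V\|_k$ in
$L^2$ for $j\le k$, and in $L^\infty_aL^2_x$ for $j\le k-2$.

Use \eqref{id} with $\chi=1$. The energy is comparable to $\|\dot V\|_{L^2}^2$,
and $N^\pm$ is bounded. For $j=0$ the first form in \eqref{P} gives
$|\mathcal P|\le C\|V\|_k^2$. For $j\ge1$ the second form gives the same bound,
since $\|q\|_{L^2}\le\|\na'p\|_{L^2H^{k-1}}$. After one integration by parts in
$x$, the terms containing $\nu$ are at most
\[
-c\nu\|\dot V_x\|_{L^2}^2+C\nu\|\dot V\|_{L^2}\|\dot V_x\|_{L^2}
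\le C\|\dot V\|_{L^2}^2.
\]
This proves the estimate for the $L^2H^k$ norm.

Next fix $a$ and $j\le k-2$. Multiply \eqref{w} by $w^\pm$, sum over the signs,
and integrate in $x$ only. By \eqref{pest}, the pressure term is now a source of
size $C\|V\|_k$ in $L^2_x$. The terms containing $\nu$ are handled as before.
Thus $\frac d{dt}\sum_\pm\|w^\pm(t,\cdot,a)\|_{L^2_x}^2\le C\|V\|_k^2$.
Integrate in time and take the supremum over $a$.
\end{proof}

\begin{proposition}\label{prop-diff}
Let $V,V'\in\cK_R$ solve \eqref{Snu} on $[0,T]$ with parameters $\nu,\nu'$.
Assume that $V$ satisfies \eqref{stab} with a bounded Lipschitz function
$U(x,a)$. Then
\[
\|(V-V')(t)\|_{L^2H^1}\le Ce^{Ct}\big(\|(V-V')(0)\|_{L^2H^1}+\nu+\nu'\big).
\]
\end{proposition}
\begin{proof}
The difference $\delta V$ solves \eqref{lin} with $q=\delta p$ and
\begin{align*}
r_1&=-2(\delta u_1)v'_x-\delta(z^+z^-)g'_x-(\delta\cA)\na'p'
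+\nu v_{xx}-\nu'v'_{xx},\\
r_2&=\nu g_{xx}-\nu'g'_{xx}.
\end{align*}
The functions $V'_x,V'_{xx},\na'p'$ and $\pa_x\na'p'$ are bounded. Hence $r_1$
and $r_2$ are bounded in $L^2H^1$ by $C(\|\delta V\|_{L^2H^1}+\nu+\nu')$. By
\eqref{dp}, $\|\na'\delta p\|_{L^2}\le C\|\delta V\|_{L^2H^1}$. Apply \eqref{id}
with $\chi=1$ to $\delta V$ and to $\pa_x\delta V$, using the first and the
second form in \eqref{P} respectively. Gronwall's inequality finishes the proof.
\end{proof}

\section{Construction of the solution}
We prove Theorem \ref{thm1}. Put $U_0(x,a)=U(x,Y(0,x,a))$. This is a bounded
Lipschitz function.

\subsection{The approximate solutions}
For $\nu>0$ we solve \eqref{Snu} with the data
$V_*+e^{\nu\pa_x^2}(V_0-V_*)$. These data lie in every $V_*+X^l$. They have no
larger $X^k$ norm than $V_0$, and they differ from $V_0$ by $O(\nu)$ in
$L^\infty$ and in $L^2H^1$.

The semigroup $e^{\nu t\pa_x^2}$ preserves solenoidal fields, and it maps
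$X^{l-1}$ to $X^l$ with norm at most $C(1+(\nu t)^{-1/2})$. Since $\cF$ is
locally Lipschitz, Duhamel's formula and a contraction argument give a local
solution $V^\nu$. The bound \eqref{tame} is linear in the highest norm. So the
singular Gronwall inequality shows that $V^\nu$ continues in every $X^l$ as long
as it stays in some $\cK_R$.

Choose $\delta_0\le1$ so small that $\|V-V_0\|_{L^\infty}\le\delta_0$ implies
$J\ge\frac12\inf J_0$ and $h_1-|u_1-U_0|\ge\frac32c_0$. This fixes the constant
$C_0$ of Proposition \ref{prop-ap} for $k=5$. Take $R$ with
$R^2\ge4C_0\|V_0\|_5^2$ and $R\ge2/\inf J_0$. As long as $\|V^\nu\|_5\le R$ and
$\|V^\nu-V_0\|_{L^\infty}\le\delta_0$, we have
\[
\|V^\nu(t)\|_5^2\le\tfrac14R^2e^{Ct},\qquad
\|V^\nu(t)-V_0\|_{L^\infty}\le C(t+\nu).
\]
By continuity, for small $\nu$ both assumptions hold on an interval $[0,T]$ with
the dependence stated in the theorem. Proposition \ref{prop-ap} then bounds
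$V^\nu-V_*$ in $L^\infty(0,T;X^k)$, uniformly in $\nu$.

\subsection{The limit}
By Proposition \ref{prop-diff}, $V^\nu$ converges in $C([0,T];L^2H^1)$ to some
$V\in\cK_R$, and $V-V_*\in L^\infty(0,T;X^k)$. By \eqref{dp},
$\cF(V^\nu)\to\cF(V)$ in $L^2$, so $V$ solves \eqref{S}. Proposition
\ref{prop-equiv} gives the laminated solution and equality in \eqref{diss}.
Since $|U(x,Y(t,x,a))-U_0(x,a)|\le Ct$, condition \eqref{stab} holds after
decreasing $T$. Uniqueness and part 2 follow from Proposition \ref{prop-diff}
with $\nu=\nu'=0$.

\subsection{Regularity across the field}
Let $\delta$ now denote the difference between the values on two lines $a$ and
$a'$. Set $f=F(V)+\cA\na'p$. By \eqref{pest} and \eqref{tame}, the functions
\[
\pa_ap_x=\pa_xp_a,\qquad\pa_af_2=-\pa_xf_1,\qquad
\pa_a\pa_x(v_2,g_2)=-\pa_x^2(v_1,g_1)
\]
are bounded in $L^\infty H^1$. Formula \eqref{pa} therefore gives
\[
\|\delta(\cA\na'p)\|_{H^1_x}\le C\big(|a-a'|+\|\delta V\|_{H^1_x}\big).
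\]
So $\delta V$ solves the equations \eqref{lin}, with the coefficients of the
line $a$, with $q=0$ and $r_2=0$, and with a source $r_1$ that obeys the same
bound. The estimate of \eqref{w} on a single line, applied to $\delta V$ and
$\pa_x\delta V$, proves part 3. \qed

\section{Uniqueness among dissipative solutions}
We prove Theorem \ref{thm2}. After decreasing $c_0$, we may assume that $U$ is
smooth. Quantities that belong to the laminated solution carry a bar and are
functions of $(t,x,a)$. Let $(Z^\pm,p)$ be a dissipative solution with the same
data, and let $\psi$ be \emph{its} flux function. Integrals in this section are
taken over the physical domain, and constants may depend on
$\|Z^\pm\|_{L^\infty}$.

\subsection{Comparison on equal flux labels}
By Lemma \ref{lem-psi}, $\psi$ is Lipschitz, equals $0$ and $1$ on the two
walls, and $\psi(t,\cdot)$ has the same distribution as $\psi(0,\cdot)$. Hence
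$0\le\psi\le1$, and preimages of null sets under $\psi(t,\cdot)$ are null. We
evaluate every function $f(t,x,y,a)$ at $a=\psi(t,x,y)$. Let $\na_0$ denote the
gradient in $(x,y)$ at fixed $a$, and put
$\cD_\pm f=\pa_tf+Z^\pm\cdot\na_0f$, again at fixed $a$. If $f$ is smooth in
$a$, the composite function satisfies
\begin{equation}\label{chain}
(\pa_t+Z^\pm\cdot\na)f=\cD_\pm f,\qquad h\cdot\na f=h\cdot\na_0f.
\end{equation}
No derivative in $a$ appears.

The functions used below are rough in $a$, so we first mollify them in $a$. For
this we extend them across $a=0,1$, oddly for second components of test fields
and evenly otherwise. Each of them is a finite sum of products of a smooth
function of $(t,x,y)$ and a function of $(t,x,a)$. The latter and its first
derivatives in $t$ and $x$ are bounded in $L^\infty_aH^1_x$. For almost every
$t$, their mollifications thus converge boundedly, and uniformly in $x$ for
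almost every $a$. So they converge almost everywhere after the substitution
$a=\psi$. This justifies \eqref{chain} in the integral identities below. It also
justifies the ordinary chain rule for $\bar Y,\bar Y_t,\bar Y_x$ and $\bar p$,
whose $a$-derivatives are bounded in $L^\infty_aH^1_x$.

Define
\[
W^\pm=Z^\pm-\bar Z^\pm,\qquad d=y-\bar Y,\qquad
\Pi=(\bar p_x-\bar p_a\bar h_2,\ \bar p_a\bar h_1),
\]
and write $|W|=|W^+|+|W^-|$. The function $d$ is Lipschitz, and it vanishes on
the walls and at $t=0$. From \eqref{Y} and \eqref{line} we obtain
\begin{gather}
\na d=(\bar Jh_2-\bar Y_x,\ 1-\bar Jh_1),\qquad
\cD_-d=W_2^--\bar Y_xW_1^-,\label{d}\\
\cD_\mp\bar Z^\pm=-\Pi+W_1^\mp\pa_x\bar Z^\pm.\label{DZ}
\end{gather}
The composite function $\bar p$ has the gradient
$(\bar p_x-\bar p_ah_2,\,\bar p_ah_1)$. Therefore
\begin{equation}\label{Pi}
|\Pi-\na\bar p|\le C|W|.
\end{equation}

\subsection{The relative energy}
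Define $\lambda^\pm$ by \eqref{lambda}, with $\bar J$, $\bar z^\pm$ and
$U=U(t,x,y)$. There is $d_0>0$ such that $\lambda^\pm(t,x,y,a)\ge c>0$ whenever
$|y-\bar Y(t,x,a)|\le2d_0$. We work on an interval $[0,t_1]$ on which
$|d|\le d_0$, so that the mollified weights are positive. Set
\[
S=\sum_\pm\lambda^\pm\bar Z^\pm=(U,\ \bar Y_t+U\bar Y_x),\qquad
\xi=\sum_\pm\lambda^\pm W^\pm=Z^-+2\lambda^+h-S.
\]
The composite field $S$ is Lipschitz in space and tangent to the walls.

Test \eqref{diss} with $\lambda^\pm$, test \eqref{weak} with
$-\lambda^\pm\bar Z^\pm$, and use the transport identity
$\frac d{dt}\int f=\int\cD_\mp f$ with $f=\frac12\lambda^\pm|\bar Z^\pm|^2$. Add
the results for both signs before removing the mollification. Since
$\lambda^++\lambda^-=1$, the terms containing $p$ combine to $\iint p\,\Theta$,
where
\[
\Theta=2h\cdot\na_0\lambda^+-\dv S.
\]
Let $\mathcal H=\frac12\sum_\pm\int\lambda^\pm|W^\pm|^2$. For almost every $t$
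we obtain
\[
\mathcal H(t)\le\int_0^t\!\!\int\Big[\sum_\pm\Big(\tfrac12|W^\pm|^2\cD_\mp\lambda^\pm
-\lambda^\pm W^\pm\cdot\cD_\mp\bar Z^\pm\Big)+p\,\Theta\Big].
\]
The functions $\cD_\mp\lambda^\pm$ are bounded. By \eqref{DZ},
\begin{equation}\label{H}
\mathcal H(t)\le\int_0^t\!\!\int\big(\xi\cdot\Pi+p\,\Theta+C|W|^2\big).
\end{equation}

\subsection{Removal of the pressure}
We have $2\lambda^+=1+\bar JU-\bar v_1$ and $\bar J_t+\pa_x\bar v_1=0$. Hence
\begin{align*}
\Theta&=\bar Jh\cdot\na U+h_1(U\bar J_x-\pa_x\bar v_1)
-U_x-U_y\bar Y_x-h_1(\bar J_t+U\bar J_x)\\
&=U_y(\bar Jh_2-\bar Y_x)-U_x(1-\bar Jh_1).
\end{align*}
By \eqref{d}, this is $\dv\zeta$ for the Lipschitz field
$\zeta=d\,(U_y,-U_x)$, which vanishes on the walls. Also $\dv\xi=\Theta$ in the
weak sense up to the walls, by \eqref{chain}. So $\xi-\zeta$ is solenoidal.

Test \eqref{weak} for $Z^+$ with $\zeta$, and subtract the transport identity
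for $\zeta\cdot\bar Z^+$. By \eqref{d} and \eqref{DZ},
\begin{align*}
\int\zeta\cdot W^+(t)
&=\int_0^t\!\!\int\big(W^+\cdot\cD_-\zeta-\zeta\cdot\cD_-\bar Z^++p\,\Theta\big)\\
&=\int_0^t\!\!\int\big(\zeta\cdot\Pi+p\,\Theta+O(|W|^2+d^2)\big).
\end{align*}
Subtracting this from \eqref{H} cancels $p$. The remaining linear term is in
fact quadratic, by \eqref{Pi}:
\[
\int(\xi-\zeta)\cdot\Pi=\int(\xi-\zeta)\cdot(\Pi-\na\bar p)
\le C\int(|W|^2+d^2).
\]
Finally, $\frac d{dt}\int d^2=2\int d\,\cD_-d\le C\int(|W|^2+d^2)$. For a large
constant $K$ we conclude that
\[
c\int(|W|^2+d^2)(t)\le\mathcal H-\int\zeta\cdot W^++K\int d^2
\le C\int_0^t\!\!\int(|W|^2+d^2).
\]
Gronwall's inequality gives $W^\pm=0$ and $d=0$ on $[0,t_1]$. Thus $\psi$ is the
flux function of the laminated solution, and the two solutions agree there.
Since $d$ is Lipschitz in time, the assumption $|d|\le d_0$ then holds on an
interval that is longer by a fixed amount. Repeating the argument covers
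$[0,T]$. \qed

\section{Global solutions}
We prove Theorem \ref{thm3}. Apply Theorem \ref{thm1} with $k=9$ and $U=0$, and
let $[0,T_*)$ be the maximal interval on which the solution has this regularity
and satisfies $\inf(h_1-|u_1|)>\frac14$. If $\|V\|_5$ stays small on this
interval, then $T_*=\infty$.

\subsection{The null structure}
Put $\pa_\pm=\pa_t\pm\pa_x$ and
\[
\alpha=v+(g-g_*),\qquad\beta=v-(g-g_*),\qquad
\gamma=v_t-g_x=\pa_-\alpha=\pa_+\beta.
\]
These fields are solenoidal. The perturbations of the speeds are
$\kappa_+=z^+-1=\alpha_1/J$ and $\kappa_-=z^-+1=\beta_1/J$. A direct
computation gives
\[
2u_1v_x+(z^+z^-+1)g_x=b_+\beta_x+b_-\alpha_x=:B,\qquad
b_\pm=\kappa_\pm\big(1\mp\tfrac12\kappa_\mp\big).
\]
The system \eqref{S} becomes
\begin{equation}\label{gam}
\gamma+B+\cA\na'p=0.
\end{equation}
Every term of $B$ contains a factor from $\alpha$ and a factor from $\beta$.

Fix $T\ge1$. Let $\theta(s)=\langle s\rangle^{-2}+T^{-1}$ and
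$\theta_\pm=\theta(x\pm t)$. All constants below are independent of $T$. For a
weight $\omega(x)$ and $I(x_0)=(x_0-1,x_0+1)$, define
\[
|f|_{j,\omega}=\sup_{x_0}\frac{\|f\|_{L^2_aH^j(I(x_0))}}{\omega(x_0)},\qquad
[f]_{j,\omega}=\sup_{x_0}\frac{\|f\|_{L^\infty_aH^j(I(x_0))}}{\omega(x_0)}.
\]
Our energy is
\[
M(t)=|\alpha|_{8,\theta_+}+|\alpha|_{7,\theta_+^2}+[\alpha]_{5,\theta_+^2}
+|\beta|_{8,\theta_-}+|\beta|_{7,\theta_-^2}+[\beta]_{5,\theta_-^2}.
\]
It is finite and continuous in $t$, because $\theta\ge T^{-1}$ and $V_t$ is
locally bounded in $X^8$. Also $M(0)\le C\ep$.

Assume that $M\le\delta$ on $[0,t]$, where $t<\min(T,T_*)$ and $\delta$ is
small. Then, pointwise,
\[
|\pa_x^j\alpha|\le C\delta\theta_+^2,\qquad
|\pa_x^j\beta|\le C\delta\theta_-^2\qquad(j\le4).
\]
In a product that carries at most $9$ derivatives in total, at most one factor
carries more than $4$. We estimate all the other factors pointwise. With
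$\omega=\theta_+\theta_-$ this gives
\begin{equation}\label{B}
|B|_{7,\omega}+|B|_{6,\omega^2}+[B_2]_{5,\omega^2}\le C\delta^2.
\end{equation}
For the last term we used
$[\alpha_2]_{6,\theta_+^2}+[\beta_2]_{6,\theta_-^2}\le C\delta$, which follows
from \eqref{trace}.

\subsection{The pressure}
Let
$P=|\na'p|_{7,\omega}+|\na'p|_{6,\omega^2}+[\na'p]_{5,\omega^2}$. The same three
norms of $(\cA-I)\na'p$ are at most $C\delta P$. Let $\mathbb Q$ be the
orthogonal projection onto gradients. By \eqref{gam},
\[
\na'p=-\mathbb Q\big(B+(\cA-I)\na'p\big).
\]
Lemma \ref{lem-Q} and \eqref{B} bound the norms $|\cdot|_{7,\omega}$ and
$|\cdot|_{6,\omega^2}$ of $\na'p$, and hence of $\gamma$, by
$C(\delta^2+\delta P)$. By \eqref{trace}, the same bound holds for
$[p_x]_{5,\omega^2}$ and $[\gamma_2]_{5,\omega^2}$. It then holds for
$[p_a]_{5,\omega^2}$, by the second component of \eqref{gam}. Hence
$P\le C\delta^2$. Together with \eqref{gam} and \eqref{line}, this yields
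\begin{equation}\label{pt}
|\na'p|+|\gamma|+|D_\mp z^\pm|\le C\delta^2\omega^2.
\end{equation}

As in Section 4, $\dot V=\pa_x^j(V-V_*)$ solves \eqref{lin} with $q=\pa_x^jp$,
$r_2=0$ and $r_1=\mathcal C_j$. The commutator \eqref{Cj} can be written as
\[
\mathcal C_j=-[\pa_x^j,b_+]\beta_x-[\pa_x^j,b_-]\alpha_x-[\pa_x^j,\cA]\na'p.
\]
No factor in it carries more than $j$ derivatives, and $\na'p$ carries at most
$j-1$. Therefore $\mathcal C_j$ and $r^\pm$ are bounded by $C\delta^2$ in the
norms
\begin{equation}\label{r}
|\cdot|_{0,\omega}\quad(j\le8),\qquad
|\cdot|_{0,\omega^2}\quad(j\le7),\qquad
[\cdot]_{0,\omega^2}\quad(j\le5).
\end{equation}

\subsection{Estimates along the characteristics}
We estimate $\beta$. Fix $x_0$ and let $\chi=\chi_0(x-t-x_0)$, where
$\chi_0\ge0$ is smooth, equals $1$ on $[-1,1]$, and is supported in $(-2,2)$. On
the support of $\chi$ we have $\theta_-\sim\theta_0:=\theta(x_0)$ and
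$\theta_+\sim\theta(x_0+2t)$. Note that
\begin{equation}\label{int}
\int_0^T\theta(x_0+2s)\,ds\le C.
\end{equation}
The norms in this subsection are taken over the support of $\chi$. We write
$\dot\alpha=\pa_x^j\alpha$ and $\dot\beta=\pa_x^j\beta$, so that
$w^+=\dot\alpha+\kappa_+\dot g$ and $w^-=\dot\beta+\kappa_-\dot g$.

\smallskip\noindent\emph{Step 1: $j=8$.}
Use \eqref{id} with $U=-1$. Then $\lambda^+=-\beta_1/2$,
$\lambda^-=1+\beta_1/2$ and $\dot v+U\dot g=\dot\beta$. We have
$\|w^\pm\|_{L^2}\le C\delta\theta_\pm$. Since $\pa_+\chi=0$,
\[
N^-=\chi\,\pa_+(\lambda^-\cG)+\pa_x(\kappa_+\chi\lambda^-\cG).
\]
As $\pa_+\beta=\gamma$ and $\pa_+\alpha=\gamma+2\alpha_x$, this gives
$|N^-|\le C\delta\theta_+^2$. Every term of $N^+$ contains $\beta$, $\beta_x$ or
$\beta_t=\gamma-\beta_x$, so $|N^+|\le C\delta\theta_-^2$. Moreover,
\[
\|r^\pm\|_{L^2}+\|q\|_{L^2}\le C\delta^2\theta_+\theta_-,\qquad
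\|\lambda^\pm w^\pm\|_{L^2}+\|\dot\beta\|_{L^2}\le C\delta\theta_-.
\]
With the second form in \eqref{P}, the right side of \eqref{id} is at most
$C\delta^3\theta_0^2\theta(x_0+2t)$. The part of the energy that contains
$\lambda^+$ has no sign, but it is bounded by $C\delta^3\theta_0^2$. By
\eqref{int},
\[
\int\chi|w^-|^2\le C(\ep^2+\delta^3)\theta_0^2.
\]
Since $\|\kappa_-\dot g\|_{L^2}\le C\delta^2\theta_0^2$, the same bound holds
for $\dot\beta$.

\smallskip\noindent\emph{Step 2: $j\le7$.}
Write the first equation of \eqref{lin} as
\[
\pa_+\dot\beta+b_+\dot\beta_x+\cA\na'q=\mathcal C_j-b_-\dot\alpha_x,
\]
and multiply it by $\chi\cG\dot\beta$. As in Step 1,
$|\pa_+(\chi\cG)+\pa_x(b_+\chi\cG)|\le C\delta\theta_+^2$. The right side is
bounded in $L^2$ by $C\delta^2\theta_-^2\theta_+$. Here we use \eqref{r} for
$\mathcal C_j$, and $|\alpha|_{8,\theta_+}\le\delta$ for the last term. The
pressure contributes $-\int\chi\na'q\cdot\dot\beta$, which equals
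$\int q\chi_x\dot\beta_1$ when $j\ge1$. In either case it is controlled by
$|\na'p|_{6,\omega^2}$. Thus
\[
\frac d{dt}\int\chi\,\cG\dot\beta\cdot\dot\beta
\le C\delta^3\theta_0^4\,\theta(x_0+2t),
\]
and so $\int\chi|\dot\beta|^2\le C(\ep^2+\delta^3)\theta_0^4$.

\smallskip\noindent\emph{Step 3: $j\le5$, on a single line.}
Fix $a$. Multiply $D_+w^-=-\cA\na'q+r^-$ by $\chi w^-$ and integrate in $x$. We
have $\|w^-\|_{L^2_x}\le C\delta\theta_0^2$ and
$|\chi_t+(z^+\chi)_x|\le C\delta\theta_+^2$. By \eqref{r} and the bound on $P$,
the right side of the equation is at most $C\delta^2\omega^2$ in $L^2_x$. Hence
\[
\int\chi|w^-|^2\,dx\le C(\ep^2+\delta^3)\theta_0^4.
\]
The same bound follows for $\dot\beta$, uniformly in $a$.

\subsection{End of the proof}
The estimates for $\alpha$ are identical, with $\chi=\chi_0(x+t-x_0)$, $U=1$ and
the two signs exchanged. We have shown that
$M(t)\le C_1(\ep+\delta^{3/2})$, and we may assume $M(0)\le C_1\ep$. Take
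$\delta=4C_1\ep$. For small $\ep$, continuity gives $M\le\delta$ on
$[0,\min(T,T_*))$. Letting $T\to\infty$, we obtain the same bound on $[0,T_*)$
with $\theta(s)=\langle s\rangle^{-2}$. It implies $\|V\|_5\le C\ep$, so
$T_*=\infty$.

The pointwise estimates in the theorem follow from \eqref{pt} and the formulas
\[
Z^+-e_1=(\kappa_+,\ \alpha_2+\kappa_+g_2),\qquad
Z^-+e_1=(\kappa_-,\ \beta_2+\kappa_-g_2).
\]
Finally, $\pa_-\alpha=\pa_+\beta=\gamma$, and
\[
\int_t^\infty\langle x_0\rangle^{-4}\langle x_0\pm2s\rangle^{-4}\,ds
\le C\langle t\rangle^{-3}
\]
uniformly in $x_0$. So $\alpha$ and $\beta$ converge along their characteristics
at the stated rate, and their limits define $V_L$ and $V_R$. \qed

\section{Further discussion}
\subsection{Sharpness of the stability condition}
\begin{proposition}\label{prop-sharp}
Let $u^{(i)}$ and $0<h^{(1)}\le h^{(2)}$ be constants with
$|u^{(1)}-u^{(2)}|>h^{(1)}+h^{(2)}$. There is $c_1>0$ such that the following
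holds for every large integer $n$ and a suitable $\ell_n\in(0,1)$. Consider the
steady flow $(u,h)=(u^{(i)}e_1,h^{(i)}e_1)$, with $i=1$ for $y<\ell_n$ and $i=2$
for $y>\ell_n$. Its linearization has a mode of wave number $n$ that grows at
least like $e^{c_1nt}$.
\end{proposition}
\begin{proof}
The linearization is \eqref{lin} with $r_1=r_2=0$ and
$\cA=\operatorname{diag}(J,1/J)$. Take $\dot v=\pa_tr$ and $\dot g=\pa_xr$,
where $r=(-\Phi_a,\Phi_x)$ and $\Phi=\varphi\,e^{in(x-ct)}$. Eliminating $q$ and
using $dy=J\,da$, we find
\[
(\varpi\varphi_y)_y=n^2\varpi\varphi,\qquad\varphi|_{y=0,1}=0,\qquad
\varpi=(c-u_1)^2-h_1^2.
\]
For two layers with interface $y=\ell$, a solution exists when
$\vartheta\varpi^{(1)}+(1-\vartheta)\varpi^{(2)}=0$, where
$\vartheta/(1-\vartheta)=\coth(n\ell)/\coth(n(1-\ell))$. This relation reads
\[
\big(c-\vartheta u^{(1)}-(1-\vartheta)u^{(2)}\big)^2
=\vartheta(h^{(1)})^2+(1-\vartheta)(h^{(2)})^2
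-\vartheta(1-\vartheta)\big(u^{(1)}-u^{(2)}\big)^2.
\]
The right side is negative at $\vartheta=h^{(2)}/(h^{(1)}+h^{(2)})\ge\frac12$,
and hence at some $\vartheta_*\in(\frac12,1)$. Choose $\ell_n=s/n$ with
$\coth s=\vartheta_*/(1-\vartheta_*)$. Then $\vartheta\to\vartheta_*$, and one
root has $\operatorname{Im}c\ge c_1>0$ for large $n$.
\end{proof}

These flows are constant along the field and take only the two given values.
So no estimate of the type in Theorem \ref{thm1} holds for their
linearizations, even when \eqref{syr} is satisfied. We have not proved a
nonlinear ill-posedness statement.

\subsection{Variable density and reversed fields}
Let the density be a measurable function $\varrho(a)$, bounded above and below
by positive constants. Using $h/\sqrt\varrho$ in place of $h$, one arrives at
\eqref{S} with $\cA$ replaced by $\varrho^{-1}\cA$. The proofs of existence,
uniqueness and continuous dependence in Theorem \ref{thm1} never differentiate
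$\cA$ in $a$, so they apply without change.

If $(u,h)$ is laminated and $\iota(a)\in\{-1,1\}$ is measurable, then
$(u,\iota(\psi)h)$ is again a weak solution, because the change only exchanges
$Z^+$ and $Z^-$ on some lines in \eqref{line}. The existence statements thus
include fields that reverse direction from layer to layer.

\subsection{Three dimensions}\label{sec-3d}
For flows that do not depend on a third variable, the additional components
solve $D_\mp(u_3\pm h_3)=0$ on each line. Our solutions therefore give solutions
of the three-dimensional system, with any number of sheets. Perturbations that
depend on the third variable are not covered, and Theorem \ref{thm1} cannot hold
for them under \eqref{stab} alone. Indeed, a jump of $u_3$ between two layers
with $h_3=0$ is Kelvin--Helmholtz unstable. We leave open whether a theory for
many sheets exists under a condition that keeps neighbouring fields
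non-collinear.

\appendix
\section{Auxiliary estimates}
\subsection{Product and commutator estimates}
For functions on $\bbX$ and $j\ge1$ we use the Moser inequalities \cite{Maj}
\begin{align}
\|[\pa_x^j,f]q\|_{L^2}&\le C\big(\|f_x\|_{L^\infty}\|q\|_{H^{j-1}}
+\|f_x\|_{H^{j-1}}\|q\|_{L^\infty}\big),\label{moser1}\\
\|fq\|_{H^j}&\le C\big(\|f\|_{L^\infty}\|q\|_{H^j}
+\|f_x\|_{H^{j-1}}\|q\|_{L^\infty}\big).\label{moser2}
\end{align}
We also use $\|e(V)-e(V_*)\|_{H^j}\le C\|V-V_*\|_{H^j}$, valid when $e$ is
smooth on $\{J>0\}$ and $V$ takes values in a fixed compact subset. These
inequalities are applied for each fixed $a$. The $L^2$ or $L^\infty$ norm in $a$
is taken afterwards, and the $L^\infty_x$ factors are always placed in
$L^\infty_a$.

\subsection{The projection onto gradients}
\begin{lemma}\label{lem-Q}
Let $\bbX=\bbR$, and let the weight satisfy
$\omega(x)\le C_2\langle x-x'\rangle^8\omega(x')$ for all $x,x'$. Then
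$|\mathbb Qf|_{j,\omega}\le C(C_2,j)\,|f|_{j,\omega}$ for $f\in L^2H^j$.
\end{lemma}
\begin{proof}
Expand $f_1$ in $\cos n\pi a$ and $f_2$ in $\sin n\pi a$, and let $\eta$ be the
Fourier variable dual to $x$. The projection $\mathbb Q$ is the identity on the
mode $n=0$. On the mode $n\ge1$ it has the symbol
\[
\frac1{\eta^2+n^2\pi^2}
\begin{pmatrix}\eta^2&-in\pi\eta\\ in\pi\eta&n^2\pi^2\end{pmatrix},
\]
which is holomorphic and bounded for $|\operatorname{Im}\eta|\le1$, uniformly in
$n$. So $e^{\pm x}\mathbb Qe^{\mp x}$ is bounded on $L^2$. It follows that
$1_{I(x_0)}\mathbb Q1_{I(x_1)}$ has norm at most $Ce^{-|x_0-x_1|}$. Sum over
integers $x_1$, and use that $\mathbb Q$ commutes with $\pa_x$.
\end{proof}

\end{document}
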